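# Exact quantization and small ball constants for fractional Brownian sheets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove sharp asymptotics for the quantization error, the entropy coding error and the logarithmic small ball probability of the fractional Brownian sheet, in every dimension $d\ge2$ and every $L^p$ norm, $1\le p\le\infty$. The constants are explicit unless $(d,p)=(2,\infty)$. For example, the three-parameter Brownian sheet satisfies
$$
-\log\mathbb P\Big(\sup_{[0,1]^3}|B|\le\varepsilon\Big)\sim\frac{4096}{1125\,\pi^4}\,\frac{\log^5(1/\varepsilon)}{\varepsilon^2}.
$$

## 1. Introduction

Fix $H\in(0,1)$ and put $\alpha=H+\frac12$. The fractional Brownian sheet $B$ on the unit cube of $\mathbb R^d$ is the continuous centered Gaussian field with covariance $\prod_iK_H(s_i,t_i)$, where
$$K_H(s,t)=\tfrac12\big(|s|^{2H}+|t|^{2H}-|s-t|^{2H}\big).$$
Let $\|\cdot\|$ be the $L^p$ norm on $[0,1)^d$. For $p=\infty$ we mean the supremum norm on bounded Borel functions.

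The *quantization error* $D^{\rm qu}(r|q)$ is the infimum of $(\mathbb E\|B-\hat B\|^q)^{1/q}$ over functions $\hat B$ of $B$ taking at most $e^r$ values. The *entropy coding error* $D^{\rm en}(r|q)$ is the same infimum over discrete $\hat B$ with entropy $\mathbb H(\hat B)\le r$. The *small ball function* is $\phi_B(\varepsilon)=-\log\mathbb P(\|B\|\le\varepsilon)$.

### Previous results

* For $d=1$, Dereich and Scheutzow [DS] proved that both coding errors are asymptotic to $\kappa r^{-H}$, with the same constant for all moments. Their argument does not evaluate $\kappa$. The small ball constant also exists; see [LS].
* For $p=2$, eigenvalue methods give exact constants in every dimension. See Luschgy and Pagès [LP] for quantization, and Karol', Nazarov and Nikitin [KNN] for small balls.
* For $p=\infty$ and $d\ge2$, even the order of magnitude was a long-standing problem. It was found for $d=2$ by Talagrand [T1] when $H=\frac12$, and by Belinsky and Linde [BL] for general $H$. For $d\ge3$, upper bounds on $\phi_B$ are in [DKLL, KüL] and partial lower bounds are in [BLV]. Bilyk, Neumayer and Ullrich [BNU] recently determined the order of $\phi_B$ and of the quantization error in all dimensions.

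These uniform-norm results hold up to unspecified multiplicative constants. The general tools for Banach norms [KL, DFMS, Mo] also lose constant factors. To my knowledge, for $d\ge2$ and $p\ne2$ none of the limiting constants was known to exist.

### The result

For $p<\infty$ put
$$\nu=(d-1)\alpha,\qquad \omega=(\mathbb E|\mathcal N(0,1)|^p)^{1/p},\qquad \Theta=1 .$$
For $p=\infty$, let $w$ be the derivative of the least concave majorant on $[1/d,1]$ of
$$v(u)=\sum_{j=0}^d(-1)^j\binom dj(1-ju)_+^{d-1},$$
and put
$$\nu=(d-1)\alpha+\tfrac12,\qquad\omega=\sqrt{2d},\qquad\Theta=\int_{1/d}^1w(u)^{\frac{2H+1}{2H+2}}\,du .$$

**Theorem 1.** *Let $d\ge2$, $0<H<1$ and $1\le p\le\infty$. There are $\kappa_{\rm c},\kappa_{\rm s}\in(0,\infty)$ such that, for all $q\in(0,\infty)$ and $q'\in(0,\infty]$,*
$$D^{\rm qu}(r|q)\sim D^{\rm en}(r|q')\sim\kappa_{\rm c}\,r^{-H}(\log r)^\nu\qquad(r\to\infty),$$
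$$\phi_B(\varepsilon)\sim(\kappa_{\rm s}/\varepsilon)^{1/H}\big(H^{-1}\log(1/\varepsilon)\big)^{\nu/H}\qquad(\varepsilon\to0).$$
*If $(d,p)\ne(2,\infty)$, then with $c_H=\Gamma(2H+1)\sin\pi H$,*
$$\kappa=\omega\,\Theta^{1+H}c_H^{d/2}H^H\Big(\frac{J}{\pi^d(d-1)!}\Big)^{\alpha},\qquad
J=\begin{cases}\alpha/H&\text{for }\kappa_{\rm c},\\[2pt] \dfrac{\pi/(2\alpha)}{\sin(\pi/(2\alpha))}&\text{for }\kappa_{\rm s}.\end{cases}\tag{1}$$

For $(d,p)=(2,\infty)$ we prove that the constants exist and that (1) bounds them from above. We do not find their values, nor the value of the constant of [DS] for $d=1$.

For $d=3$, $p=\infty$ and $H=\frac12$, one has $w(u)=\min(2,6(1-u))$ and $\Theta=2^{2/3}\cdot8/15$. This gives the formula in the abstract, and
$$D^{\rm qu}(r|q)\sim\frac{32\sqrt{10}}{75\,\pi^3}\,\frac{(\log r)^{5/2}}{\sqrt r}.$$
Whenever (1) applies, $\kappa_{\rm c}/\kappa_{\rm s}$ depends only on $H$. It equals $4/\pi$ for $H=\frac12$.

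### Method

We work first on the torus. For the upper bound, we damp about $N(\log N)^{d-1}$ Fourier coefficients, as in reverse water-filling, but with a level that depends on the shape of the frequency. The $O(N)$ highest peaks at each resolution can then be suppressed at negligible cost. The remaining maximum obeys a concave-hull formula like that of Derrida's generalized random energy model [BK].

For the lower bound, we couple an arbitrary coding error with a Gaussian vector and test it against a random density that sits on peaks of this height. The density is a variant of Kahane's multiplicative chaos, and it plays the role of the Riesz products of Halász and Temlyakov. Proposition 6 shows that its relevant Fourier coefficients are asymptotically linear in the Gaussian vector, all the way up to the critical height.

Constants $C$ may depend on fixed parameters, but never on the variable tending to its limit. For vectors, $|\ell|=\sum_i|\ell_i|$, and inequalities are coordinatewise.

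## 2. Reduction to two costs

We use three standard facts about a centered Gaussian vector $X$ in a separable Banach space. Let $\mathcal B$ be its Cameron–Martin unit ball and $\Phi$ the standard normal distribution function.

* **Gaussian correlation** [Ro]. Closed symmetric convex sets are positively correlated.
* **Anderson and Cameron–Martin** [Le]. For such a set $A$, $\mathbb P(X\in A+h)\le\mathbb P(X\in A)$ for every $h$. If $h\in\rho\mathcal B$, then $\mathbb P(X\in A+h)\ge e^{-\rho^2/2}\mathbb P(X\in A)$. The first inequality implies that $\phi_X$ increases with the covariance.
* **Isoperimetry** [Le]. If $\mathbb P(X\in A)\ge\Phi(a)$, then $\mathbb P(X\in A+\rho\mathcal B)\ge\Phi(a+\rho)$.

Define
$$\psi_X(\varepsilon)=\inf\{\mathbb H(\hat X):\|X-\hat X\|\le\varepsilon\text{ a.s.}\},$$
where $\hat X$ is discrete and may be randomized. Each value of $\hat X$ has probability at most $e^{-\phi_X(\varepsilon)}$, so $\phi_X\le\psi_X$.

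We write $F$ for either *cost*, $\phi$ or $\psi$. For jointly Gaussian $X,X'$,
$$F_{X+X'}(\varepsilon+\varepsilon')\le F_X(\varepsilon)+F_{X'}(\varepsilon').\tag{2}$$
This follows from Gaussian correlation for $\phi$, and from subadditivity of entropy for $\psi$. The same reasons give *patching*: if the domain is split into $k$ pieces, the cost at precision $k^{1/p}\varepsilon$ is at most the sum of the costs of the restrictions at precision $\varepsilon$. Linear contractions increase neither cost.

**Lemma 2.** *Let $\mathcal C$ be finite with $\mathbb P(\operatorname{dist}(X,\mathcal C)\le\varepsilon)\ge e^{-a}$. For $\lambda,t\ge1$ and $\delta>0$ there is a set $\mathcal C_t$ with*
$$\mathbb P(\operatorname{dist}(X,\mathcal C_t)>\varepsilon+\delta)\le e^{-t^2/2},\qquad
\log|\mathcal C_t|\le\log|\mathcal C|+\phi_X(\lambda\delta/2)+\lambda^2(t^2+2a).$$
*Moreover, with an absolute constant $C$ and a nonrandomized $\hat X$,*
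$$\psi_X(\varepsilon+\delta)\le\log|\mathcal C|+\phi_X(\lambda\delta/2)+C\lambda^2(1+a).$$

*Proof.* We use the packing argument of [KL]. Put $\rho=t+\sqrt{2a}$, and take a maximal family $\{h_i\}\subset\rho\mathcal B$ with mutual distances greater than $\delta$. The balls of radius $\lambda\delta/2$ around the points $\lambda h_i$ are disjoint. Each has probability at least $\exp(-\lambda^2\rho^2/2-\phi_X(\lambda\delta/2))$, which bounds their number. By isoperimetry, $\mathcal C_t=\mathcal C+\{h_i\}$ works.

For the last claim, let $T$ be the first integer $t\ge1$ with $\operatorname{dist}(X,\mathcal C_t)\le\varepsilon+\delta$. Use a nearest point of $\mathcal C_T$. Its entropy is at most $\mathbb H(T)+\mathbb E\log|\mathcal C_T|$, and both $\mathbb H(T)$ and $\mathbb ET^2$ are bounded by absolute constants. ∎

**Lemma 3.** *Theorem 1 follows if, for both costs and the corresponding $\kappa$,*
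$$F_B(\varepsilon)\sim(\kappa/\varepsilon)^{1/H}\big(H^{-1}\log(1/\varepsilon)\big)^{\nu/H}.\tag{3}$$

*Proof.* Put $f(r)=\kappa_{\rm c}r^{-H}(\log r)^\nu$. Then $\psi_B(xf(r))\sim x^{-1/H}r$ for each $x>0$.

Fix $x>1$ and $y\in(x^{-1/H},1)$, and take a nearly optimal $\hat B$ for $\psi_B(xf(r))$. By Markov's inequality, its values of probability at least $e^{-yr}$ have total probability bounded away from zero. Apply Lemma 2 to these values, with $\delta=(x-1)f(r)$ and with $\lambda$ fixed so large that $\phi_B(\lambda\delta/2)\le(1-y)r/2$. For large $r$ this gives
$$D^{\rm en}(r|\infty)\le(2x-1)f(r).$$
With $t=r^{1/4}$, the codebook $\mathcal C_t\cup\{0\}$ and Cauchy–Schwarz give
$$D^{\rm qu}(r|q)^q\le((2x-1)f(r))^q+Ce^{-\sqrt r/4}.$$
Letting $x\downarrow1$ proves the upper bounds.

For the lower bounds, we claim that
$$\sup_{|\mathcal C|\le e^{yr}}\mathbb P\big(\operatorname{dist}(B,\mathcal C)\le xf(r)\big)\to0\qquad\text{if }0<x<y^{-H}.\tag{4}$$
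Otherwise Lemma 2 would give $\psi_B((x+\eta)f(r))\le(y+\eta)r$ along a subsequence, for every $\eta>0$. This contradicts (3).

We finish as in [DS, §5]. Let $\hat B_r$ have entropy at most $r$ and probability weights $p_r$. Let $(U,V)$ be any subsequential limit in law, in $[0,\infty]^2$, of
$$\big(\|B-\hat B_r\|/f(r),\ -r^{-1}\log p_r(\hat B_r)\big).$$
Then $\mathbb EV\le1$, and (4) gives $U\ge V^{-H}$ a.s. Jensen's inequality gives $\mathbb EU^q\ge1$. Hence $\liminf D^{\rm en}(r|q)/f(r)\ge1$ by Fatou's lemma. Finally, $D^{\rm en}\le D^{\rm qu}$, and both increase with $q$. ∎

## 3. The periodic model

On $\mathbb T^d=(\mathbb R/\mathbb Z)^d$ use the real orthonormal basis $e_n(t)=\cos(2\pi n\cdot t)+\sin(2\pi n\cdot t)$. If $b_n=b_{-n}$ and the $g_n$ are independent standard normals, then $\sum b_ng_ne_n$ is stationary, with covariance $\sum b_n^2e^{2\pi in\cdot t}$. From now on,
$$X=\sum_{n\in(\mathbb Z\setminus\{0\})^d}a_ng_ne_n,\qquad a_n=\prod_i|n_i|^{-\alpha}.$$
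For real $N\to\infty$ put
$$L=\log N,\qquad M=\frac{2^dL^{d-1}}{(d-1)!},\qquad \varepsilon_N=\omega_N\Theta\sqrt{JM}\,N^{-H},\qquad r_N=HJ\Theta MN.$$
Here $\omega_N=\omega$ for $p<\infty$, and $\omega_N=\sqrt{2dL}$ for $p=\infty$. The value of $J$ is the one for $\kappa_{\rm s}$ if $F=\phi$, and the one for $\kappa_{\rm c}$ if $F=\psi$.

**Theorem 4.** *For every $\eta>0$ and all large $N$, $F_X((1+\eta)\varepsilon_N)\le(1+\eta)r_N$. If $(d,p)\neq(2,\infty)$, then also $F_X(\varepsilon_N)\ge(1-o(1))r_N$.*

We have $\varepsilon_{xN}\sim x^{-H}\varepsilon_N$ and $r_{xN}\sim xr_N$. So the two bounds together give
$$F_X(x\varepsilon_N)\sim x^{-1/H}r_N\qquad(x>0).\tag{5}$$
The first bound alone gives the upper half of (5). We prove Theorem 4 in Sections 4–6, after four preparations.

### Counting frequencies

Put $x(n)=(\log|n_i|/L)_{i\le d}$ and $z(n)=N^{-1}\prod_i|n_i|$. Let $\mathsf U$ be the uniform probability measure on $\Delta=\{x\ge0:|x|=1\}$. Suppose that $f$ is a Borel function on $\mathbb R^d\times(0,\infty)$, continuous at $\mathsf U\otimes dz$-almost every point, with $|f|\le C\min(z^{-1/2},z^{-2\alpha})$. Then
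$$\frac1{MN}\sum_nf(x(n),z(n))\to\int_\Delta\int_0^\infty f\,dz\,d\mathsf U.\tag{6}$$

Indeed, at most $CNz(L+\log_+z)^{d-1}$ frequencies have $z(n)\le z$. So the range $z\notin[1/A,A]$ is uniformly negligible as $A\to\infty$. The same bound in dimension $d-1$ shows that at most $C_A(\delta+1/L)MN$ frequencies have both $z(n)\le A$ and $\min_i|n_i|\le N^\delta$. For continuous $f$, the remaining sum can be replaced by $2^d$ times an integral over $y\in\mathbb R_+^d$, in which $dy=NL^{d-1}dx_1\cdots dx_{d-1}\,dz$. The portmanteau theorem gives the general case.

### The simplex

By inclusion–exclusion, $v(u)=\mathsf U(\max x\le u)$. For $d=2$ we have $w=v'=2$, and we set $u_*=1$.

Let $d\ge3$. Then $v'$ is continuous and vanishes at $1/d$ and at $1$. It is proportional to the volume of the section at $x_1=u$ of the convex set $\{x\in\Delta:x_1=\max x\}$, so it is log-concave by Brunn's theorem. Let $u_*\in(1/d,1)$ maximize $v(u)/(u-1/d)$. Since $v'$ is unimodal, $w$ is constant on $[1/d,u_*]$ and equals $v'$ on $[u_*,1]$. Also, $w$ is continuous, nonincreasing and positive on $[1/d,1)$.

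**Lemma 5.** *For $d\ge3$ and $\ell\in[0,\infty)^d$,*
$$\mu_*(x\le\ell)\le\frac{(|\ell|-1)_+}{d},\qquad\text{where }\mu_*(dx)=\frac{\mathsf U(dx)}{w(\max x)}.$$

*Proof.* The case $|\ell|\le1$ is trivial, so let $|\ell|>1$. The function $\ell\mapsto\mathsf U(x\le\ell)$ is symmetric, and it is log-concave by Prékopa's theorem. Hence
$$\mathsf U(x\le\ell)\le \mathsf U(\max x\le|\ell|/d)\le w(u_*)(|\ell|-1)/d.$$
This proves the claim when $\max\ell\le u_*$.

In general, let $u$ be the least number $\ge u_*$ with $|\ell\wedge u|\ge1$. Then $\mu_*(x\le\ell\wedge u)\le(|\ell\wedge u|-1)/d$. For $u=u_*$ this was just proved, and otherwise both sides vanish. Under $\mu_*$, the variable $\max x$ has density $1$ on $(u_*,1)$. By symmetry,
$$\mu_*(x\le\ell,\ \max x>u)\le\sum_i\mu_*(u<x_i=\max x\le\ell_i)\le\frac1d\sum_i(\ell_i-u)_+.$$
Add the two bounds. ∎

Put $\tau(x)=w(\max x)^{-1/(2H+2)}$ if $p=\infty$, and $\tau=1$ if $p<\infty$. In both cases
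$$\int\tau\,d\mathsf U=\Theta.\tag{7}$$
For $p=\infty$ this uses that, on $[1/d,u_*]$, $w$ is constant and has the same integral as $v'$.

### One coefficient

Define the cost $c(\sigma)$ of damping a coefficient by $\sigma\in(0,1]$, and a damping profile $s$, as follows:
$$\begin{array}{lll}F=\phi:& c(\sigma)=\tfrac12(\sigma^2-1)-\log\sigma,& s(z)=(1+z^{-2\alpha})^{-1/2};\\[2pt]
F=\psi:& c(\sigma)=-\log\sigma,& s(z)=\min(1,z^\alpha).\end{array}$$
Direct integration gives, in both cases,
$$\int_0^\infty z^{-2\alpha}s(z)^2dz=J,\qquad\int_0^\infty c(s(z))\,dz=HJ.\tag{8}$$
For $y\ge0$ let $c^*(y)=\min_{0<\sigma\le1}(c(\sigma)+y\sigma)$. This function is continuous and nonnegative, and $c^*(0)=0$. For $y=z^{-2\alpha}s(z)$ the minimum is attained at $\sigma=s(z)$. Therefore
$$\int_0^\infty c^*(z^{-2\alpha}s(z))\,dz=(H+1)J.\tag{9}$$

### Grids

By Bernstein's inequality for derivatives, there is a grid of at most $C_\eta K^d$ points on which every trigonometric polynomial of coordinate degree at most $K$ attains at least $1/(1+\eta)$ of its uniform norm. So a stationary Gaussian polynomial of degree $K\ge2$ and variance $V$ has expected uniform norm at most $C\sqrt{V\log K}$.

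Write $\langle k\rangle=\max(1,|k|)$. Let $Z=\sum b_ng_ne_n$, where $b_n=b_{-n}$ and $|b_n|\le\prod_i\langle n_i\rangle^{-\alpha}$. Let $Z^>$ be its part with $\max|n_i|>N$. Summing over dyadic shells gives
$$\mathbb E\|Z^>\|_\infty\le C\sqrt L\,N^{-H},\qquad \mathbb E\|Z\|_\infty\le C\sqrt L\,(\|b\|_{\ell^2}+N^{-H}).\tag{10}$$

## 4. The upper bound in Theorem 4

**Step 1: the error field.** Fix $\eta>0$. We construct $\sigma_n\in(0,1]$, equal to $1$ for all but $O(MN)$ frequencies, such that
$$\sum_nc(\sigma_n)\le(1+\eta)r_N,\qquad\mathbb P\big(\|Z\|\le(1+\eta)\varepsilon_N\big)\ge e^{-CN}.\tag{11}$$
Here $Z=\sum a_n\sigma_n\zeta_ne_n$, with independent standard normals $\zeta_n$.

Let $s_A=s$ on $(0,A]$ and $s_A=1$ beyond $A$. Then $J_A=\int z^{-2\alpha}s_A^2\,dz\to J$ as $A\to\infty$.

For $p<\infty$ take $\sigma_n=s_A(z(n))$. By (6),
$$(\mathbb E\|Z\|^p)^{1/p}\sim\omega\sqrt{J_AM}\,N^{-H}.$$
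For large $A$, (11) follows from Markov's inequality, (6) and (8).

For $p=\infty$ choose $1/d=u_0<u_1=u_*<\dots<u_m=1$, with $m=1$ if $d=2$. Put
$$\delta_j=u_j-u_{j-1},\qquad w_j=\frac{v(u_j)-v(u_{j-1})}{\delta_j},\qquad\tau_j=w_j^{-\frac1{2H+2}},\qquad\tilde\Theta=\sum_j\delta_jw_j^{\frac{2H+1}{2H+2}}.$$
The $w_j$ are positive and nonincreasing. A fine partition of $[u_*,1]$ makes $\tilde\Theta$ as close to $\Theta$ as we wish.

Give $n$ the *class* $j$ if $j\ge1$ is the least index with $\max x(n)\le u_j$, and set $\sigma_n=s_A(z(n)/\tau_j)$. Use $\tau_m$ also for the unclassified frequencies, which make up $Z^>$. By (6) and (8),
$$\sum c(\sigma_n)\le(1+o(1))HJ\tilde\Theta MN.$$
The class-$j$ part $Z_j$ of $Z$ has variance
$$V_j\sim J_AMN^{-2H}\,\delta_jw_j\tau_j^{-2H}.$$

Put
$$h_j^2=2dL\delta_j,\qquad\lambda_j=\sqrt{V_j}/h_j,\qquad\lambda_{m+1}=0,\qquad Y_j=\sum_{i\le j}Z_i/\lambda_i.$$
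The polynomial $Y_j$ has degree at most $N^{u_j}$ and variance $\Sigma_j=2L(du_j-1)$. Thus $\mathbb P(|Y_j(t)|>\Sigma_j)\le N^{1-du_j}$. Apply Gaussian correlation on grids of $C_{\eta'}N^{du_j}$ points. With probability at least $e^{-CN}$, we get $\|Y_j\|\le(1+\eta')\Sigma_j$ for all $j$ simultaneously.

The $\lambda_j$ are asymptotically proportional to the nonincreasing sequence $w_j^{(2H+1)/(2H+2)}$. On the event just described, summation by parts therefore gives
$$\Big\|\sum_jZ_j\Big\|\le(1+\eta')\sum_j|\lambda_j-\lambda_{j+1}|\Sigma_j\sim(1+\eta')\sum_j\lambda_jh_j^2\sim(1+\eta')\,\tilde\Theta\sqrt{2dLJ_AM}\,N^{-H}.$$
The remainder $Z^>$ is independent of this event, and $\mathbb E\|Z^>\|=o(\varepsilon_N)$ by (10). A large $A$, a small $\eta'$ and a fine partition give (11).

**Step 2: $F=\phi$.** The log-density of the law of $Z$ with respect to that of $X$, evaluated at $Z$, is
$$\Lambda=\sum_n\big(-\log\sigma_n-\tfrac12(1-\sigma_n^2)\zeta_n^2\big).$$
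Its mean is $\sum c(\sigma_n)$. After centering, it is a sum of $O(MN)$ independent, uniformly subexponential variables. So it exceeds its mean by $\eta r_N$ with probability at most $e^{-MN/C}$. Put $\rho=(1+2\eta)r_N$. Since $M\to\infty$, the event
$$\mathcal G=\{\|Z\|\le(1+\eta)\varepsilon_N,\ \Lambda\le\rho\}$$
has probability at least $e^{-CN}$. A change of measure gives $\phi_X((1+\eta)\varepsilon_N)\le\rho+CN$, and $N=o(r_N)$.

**Step 3: $F=\psi$.** We use Shannon's random coding. Write $g_n=\sqrt{1-\sigma_n^2}\,\zeta_n'+\sigma_n\zeta_n$ with independent standard normals $\zeta'_n$, so that $X=X'+Z$. The log-density of the law of $(X,X')$ with respect to the product of its marginals is
$$\Lambda=\sum_{\sigma_n<1}\big(-\log\sigma_n+\tfrac12(g_n^2-\zeta_n^2)\big).$$
Define $\rho$ and $\mathcal G$ as before. Again $\mathbb P(\mathcal G)\ge e^{-CN}$.

Given $X$, an independent copy of $X'$ lies within $(1+\eta)\varepsilon_N$ of $X$ with probability at least $e^{-\rho}\mathbb P(\mathcal G|X)$. Among $\lceil e^\rho\rceil$ independent copies, at least one does so with probability at least
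$$\mathbb E\big[1-e^{-\mathbb P(\mathcal G|X)}\big]\ge\tfrac12\mathbb P(\mathcal G).$$
Some deterministic codebook of this size does equally well. Apply Lemma 2 to it, with $a=O(N)$ and $\delta=\eta\varepsilon_N$. By Step 2, a large fixed $\lambda$ makes $\phi_X(\lambda\delta/2)\le\eta r_N$. Hence
$$\psi_X((1+2\eta)\varepsilon_N)\le(1+3\eta+o(1))r_N.$$
Since $\eta$ is arbitrary, the upper bound is proved. ∎

## 5. Random test functions

In Sections 5 and 6 assume $(d,p)\ne(2,\infty)$. With $\tau=\tau(x)$, define
$$b_*(x,z)=J^{-1/2}\,\tau^\alpha\,(z/\tau)^{-\alpha}s(z/\tau).$$
By (8), $\int b_*^2\,dz=\tau^{2H+2}$. This equals $1$ if $p<\infty$, and $1/w(\max x)$ if $p=\infty$.

Call a nonnegative $b\in C_c^\infty(\mathbb R^d\times(0,\infty))$ *admissible* if, on $\Delta\times(0,\infty)$, it is not identically zero and satisfies $b^2\le\theta b_*^2$ almost everywhere for some $\theta\in(0,1)$. For such $b$ put
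$$\beta_n=\frac{\omega_N}{\sqrt{MN}}\,b(x(n),z(n)),\qquad\mu(dx)=\Big(\int b^2dz\Big)\mathsf U(dx).$$

For $k\in\mathbb N_0^d$ let $I_k=\{n:e^{k_i}\le|n_i|<e^{k_i+1}\text{ for all }i\}$. Put
$$\mathcal K=\{k:\big||k|-L\big|\le A\},\qquad W=\bigcup_{k\in\mathcal K}I_k,$$
with a constant $A$ so large that $W$ contains the support of $\beta$. Then $|\mathcal K|=O(M)$, $|W|=O(MN)$, and $z(n)\asymp1$ on $W$.

**Proposition 6.** *Let $b$ be admissible, let $G=(G_n)_{n\in W}$ be a standard Gaussian vector, and let $p'$ be conjugate to $p$. There is a random function $\Pi$ on $\mathbb T^d$, determined by $G$, with*
$$\mathbb E\,\Pi=0,\qquad\mathbb E\|\Pi\|_{p'}\le1,\qquad\mathbb E\sum_{n\in W}\big(\langle\Pi,e_n\rangle-\beta_nG_n\big)^2=o(\omega_N^2).$$

*Proof.* **Step 1: kernel bounds.** For $t\in[-\frac12,\frac12]^d$ with nonzero coordinates, put
$$l_i=\log\frac1{|t_i|},\qquad j=|l|-L,\qquad S_k=\exp\Big(-\sum_i(k_i-l_i)_+\Big),\qquad S=\sum_{k\in\mathcal K}S_k.$$
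Let $k\in\mathcal K$, and let $I\subset I_k$ be obtained by restricting each $|n_i|$ to an interval. For $\chi=1$ and for $\chi(n)=b(x(n),z(n))^2$,
$$\Big|\sum_{n\in I}\chi(n)e^{2\pi in\cdot t}\Big|\le C\prod_i\min(e^{k_i},e^{l_i})\le CNS_k.\tag{12}$$
For $\chi=1$ this is the bound for geometric sums. The other case follows by Abel summation in each variable, because all mixed derivatives of $\chi$ in the variables $\log|n_i|$ are bounded uniformly in $N$.

For $k\in\mathcal K$ we have
$$\sum_i(k_i-l_i)_+=\tfrac12(|k-l|-j)+O(1),\qquad |k-l|\ge|j|-A.$$
At most $C(1+R)^{d-1}$ elements of $\mathcal K$ satisfy $|k-l|\le R$. With $j_\pm=\max(\pm j,0)$, it follows that
$$S\le C(1+|j|)^{d-1}e^{-j_-}.\tag{13}$$
Under Lebesgue measure, the $l_i-\log2$ are independent standard exponentials. Hence
$$j\text{ has density at most }\frac MN(1+|j|)^{d-1}e^{-j}.\tag{14}$$
Combining (13) and (14),
$$\int S^3e^{j_+/2}dt\le CM/N.\tag{15}$$
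Finally, let $R$ be a centered stationary field with covariance $\Gamma$. By (12),
$$\mathbb E\sum_{n\in W}\langle R,e_n\rangle^2=\int\Gamma(t)\sum_{n\in W}e^{2\pi in\cdot t}\,dt\le CN\int S\,|\Gamma|\,dt.\tag{16}$$

**Step 2: $p<\infty$.** Let $Y=\sum\beta_nG_ne_n$. Its variance $h^2$ tends to $\omega^2\mu(\Delta)\in(0,\omega^2)$. Put
$$\xi=Y/h,\qquad \Pi=h\,\omega^{-p}\operatorname{sgn}(\xi)|\xi|^{p-1}.$$
Then $\mathbb E\Pi=0$, and $\mathbb E\|\Pi\|_{p'}\le h/\omega\le1$ for large $N$.

The Hermite expansion of $R=\Pi-Y$ in $\xi$ has no terms of degree $0$ or $1$. So $|\Gamma|\le C\rho^2$, where $\rho$ is the correlation function of $\xi$. By (12), $|\rho|\le CS/M$. Now (15) shows that (16) is $O(1/M)=o(1)$.

**Step 3: construction for $p=\infty$, $d\ge3$.** Tile $\mathbb R^d$ by a grid of half-open cubes $Q$ of side $\delta$, to be chosen below. The fields
$$Y_Q=\sum_{x(n)\in Q}\beta_nG_ne_n$$
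are independent and stationary, and boundedly many of them are nonzero. Let $K_Q(t)$ be their covariances. By (6),
$$h_Q^2:=K_Q(0)=2dL(\mu(Q)+o(1)).$$
Discard the cubes with $\mu(Q)=0$. Their total variance is $o(L)$, which is an allowed error. For the other cubes, $h_Q\ge1$ when $N$ is large. Put $\xi_Q=Y_Q/h_Q$ and $\rho_Q=K_Q/h_Q^2$.

Let $f_Q$ be the density of $\mathcal N(h_Q,1-\theta)$ with respect to $\mathcal N(0,1)$. Define
$$\Pi_+(G)=\prod_Qf_Q(\xi_Q),\qquad\Pi=\tfrac12\big(\Pi_+(G)-\Pi_+(-G)\big).$$
Since $\Pi_+\ge0$ and $\mathbb E\Pi_+=1$, we have $\mathbb E\Pi=0$ and $\mathbb E\|\Pi\|_1\le1$.

The field $\Pi-\sum Y_Q$ is the odd part, as a function of $G$, of $R=\Pi_+-1-\sum Y_Q$. It therefore suffices to show that (16) is $O(1)$ for this $R$.

A bivariate Gaussian integral (Mehler's formula) gives
$$\Psi(t):=\mathbb E\,\Pi_+(0)\Pi_+(t)=\prod_Q(1-\theta^2\rho_Q^2)^{-1/2}\exp\Big(\frac{h_Q^2\rho_Q}{1+\theta\rho_Q}\Big).\tag{17}$$
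The denominator $1+\theta\rho_Q$ comes from reducing the variance in $f_Q$, and it is what lets us reach the critical height. Since $\mathbb E\,\Pi_+(0)Y_Q(t)=K_Q(t)$, the covariance of $R$ is
$$\Gamma=\Psi-1-\sum_QK_Q .$$

Put $y=\sum_Q|K_Q|$. As $|\rho_Q|\le|K_Q|$, formula (17) gives $\log\Psi=\sum K_Q+O(y^2)$. It also gives $\Psi\le Ce^y$. Using the first bound for $y\le1$ and the second for $y>1$, we get
$$|\Gamma|\le Cy^2e^y.\tag{18}$$
When $\delta L\ge1$, each $I_k$ meets at most $2^d$ of the sets $\{n:x(n)\in Q\}$. So (12) and (13) give
$$y\le C_0L^{2-d}S\le C_1L^{2-d}(1+|j|)^{d-1}e^{-j_-},\tag{19}$$
where $C_0$ and $C_1$ **do not depend on $\delta$**. Because $d\ge3$ and $\theta<1$, we can choose first $\gamma>0$, and then $\delta>0$ and $\theta'$, so that
$$C_1(2\gamma)^{d-2}\le\frac12,\qquad\frac{2\theta}{1+\theta}\Big(1+\frac{2d\delta}\gamma\Big)<\theta'<1.$$

**Step 4: the region $j\le\gamma L$.** This estimate is a Fourier counterpart of the dyadic-hull variance bound in [BNU, §2]. For large $N$, (19) gives $y\le C+j_+/2$ in this region. By (18), (19) and (15),
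$$N\int_{j\le\gamma L}S|\Gamma|\,dt\le CNL^{4-2d}\int S^3e^{j_+/2}dt\le CL^{3-d}=O(1).$$

**Step 5: the region $j>\gamma L$.** Call $Q$ *active* at $t$ if $x_i\le l_i/L+2\delta$ for all $x\in Q$ and all $i$.

If $Q$ is inactive, then for some $i$ we have $x_i>l_i/L+\delta$ throughout $Q$. In this case (12) gives $|K_Q(t)|\le CLN^{-\delta}=o(1)$.

For the active cubes we use $\mu\le\theta\mu_*$. Lemma 5 gives, uniformly in $t$,
$$\sum_{Q\text{ active}}h_Q^2\le2\theta(j+2d\delta L)+o(L).$$
Also $\rho/(1+\theta\rho)\le1/(1+\theta)$ for $|\rho|\le1$. By (17) and the choice of $\delta$, we obtain $\Psi\le Ce^{\theta'j}$. Since $y\le CL\le Cj$, also $|\Gamma|\le Ce^{\theta'j}$. By (13) and (14),
$$N\int_{j>\gamma L}S|\Gamma|\,dt\le CM\int_{\gamma L}^\infty(1+j)^{2d-2}e^{-(1-\theta')j}dj\to0.\qquad∎$$

## 6. The lower bound in Theorem 4

We use the Knothe–Rosenblatt coupling, as in Talagrand's proof of the Gaussian transportation inequality [T2].

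**Lemma 7.** *Let $g=(g_n)_{n\in W}$ be a random vector with $\mathbb Eg_n^2\le1$, and let $\Xi$ be a random element. Suppose that the mean relative entropy $\mathcal D$ of the law of $g$ given $\Xi$, with respect to the standard Gaussian law, is finite. Then there is a standard Gaussian vector $G$, independent of $\Xi$, such that $\sigma_n:=\mathbb EG_ng_n\in(0,1]$ and*
$$\mathcal D\ge\sum_n\Big(\tfrac12(\mathbb Eg_n^2-1)-\log\sigma_n\Big).$$

*Proof.* Order $W$. Let $f_n$ and $\mathsf F_n$ be the density and distribution function of $g_n$ given $\Xi$ and the preceding coordinates. The variables $G_n=\Phi^{-1}(\mathsf F_n(g_n))$ are independent standard normals, independent of $\Xi$.

The conditional mean of $G_n1_{g_n>x}$ is $\Phi'(\Phi^{-1}(\mathsf F_n(x)))$. Integrating over $x$ and applying Jensen's inequality gives
$$\sigma_n=\mathbb E\int\Phi'(\Phi^{-1}(\mathsf F_n(x)))\,dx\ge\mathbb E\frac{\Phi'(G_n)}{f_n(g_n)}\ge\exp\mathbb E\log\frac{\Phi'(G_n)}{f_n(g_n)}.$$
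Insert this into the chain rule $\mathcal D=\sum_n\mathbb E\log(f_n(g_n)/\Phi'(g_n))$. Cauchy–Schwarz gives $\sigma_n^2\le\mathbb Eg_n^2\le1$. ∎

Fix an admissible $b$, and let $X_W=\sum_{n\in W}a_ng_ne_n$. We apply the lemma to each cost.

* **$F=\phi$.** Condition $(g_n)_{n\in W}$ on $\|X_W\|\le\varepsilon_N$, and take $\Xi$ constant. Gaussian correlation gives $\mathbb Eg_n^2\le1$ under this law. By Anderson's inequality, $\mathcal D=\phi_{X_W}(\varepsilon_N)\le\phi_X(\varepsilon_N)$.
* **$F=\psi$.** Take $\hat X$ with $\|X-\hat X\|\le\varepsilon_N$ and $\mathbb H(\hat X)\le\psi_X(\varepsilon_N)+1$. Let $\Xi=(\hat X,X-X_W)$. Since $g=(g_n)_{n\in W}$ is independent of $X-X_W$, the chain rule for mutual information gives $\mathcal D=I(g;\hat X\mid X-X_W)\le\mathbb H(\hat X)$.

In both cases,
$$F_X(\varepsilon_N)+1\ge\sum_{n\in W}c(\sigma_n),$$
and there is a function $V$ of $\Xi$ with $\|X_W-V\|\le\varepsilon_N$.

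Let $\Pi=\Pi(G)$ be given by Proposition 6. It is centered and independent of $V$. Also $\mathbb E\|X_W\|_2^2\le CMN^{-2H}$. By Hölder's inequality and then Cauchy–Schwarz,
$$\varepsilon_N\ge\mathbb E\langle\Pi,X_W-V\rangle=\mathbb E\langle\Pi,X_W\rangle=\sum_{n\in W}a_n\beta_n\sigma_n+o(\varepsilon_N).$$
Put $y_n=\sqrt J\,z(n)^{-\alpha}b(x(n),z(n))$. The last inequality says that
$$\sum_ny_n\sigma_n\le(J\Theta+o(1))MN.$$
Since $c(\sigma_n)\ge c^*(y_n)-y_n\sigma_n$, formula (6) gives
$$\liminf_{N\to\infty}\frac{F_X(\varepsilon_N)}{MN}\ge\iint c^*\big(\sqrt J\,z^{-\alpha}b\big)\,dz\,d\mathsf U-J\Theta .$$

The function $b_*$ is positive and continuous away from the vertices of $\Delta$. So it is an almost everywhere limit of admissible functions. Moreover,
$$\sqrt J\,z^{-\alpha}b_*=(z/\tau)^{-2\alpha}s(z/\tau).$$
By Fatou's lemma, (9) and (7), the lower limit is at least $(H+1)J\Theta-J\Theta=HJ\Theta$. This proves Theorem 4. ∎

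## 7. From the torus to the sheet

Call a centered Gaussian field $R$ *negligible* if $\phi_R(\eta\varepsilon_N)=o(r_N)$ for every $\eta>0$. By Lemma 2 with $\mathcal C=\{0\}$, the same then holds for $\psi_R$. Negligibility is preserved by scalar multiples, finite jointly Gaussian sums and domination of covariances.

**A negligible field.** Let $R=\sum_{n\in\mathbb Z^d}\tilde a_ng_ne_n$, where $\tilde a_n=\langle n_1\rangle^{-3\alpha}\prod_{i\ge2}\langle n_i\rangle^{-\alpha}$. For $y\ge1$, at most $Cy(1+\log y)^{d-2}$ frequencies have $\tilde a_n\ge y^{-\alpha}$. With $\sigma_n=\min(1,N^{-\alpha}/\tilde a_n)$, this gives
$$\sum\log(1/\sigma_n)\le CNL^{d-2}=o(r_N),\qquad\sum\tilde a_n^2\sigma_n^2\le CN^{-2H}L^{d-2}.$$
So the field $\sum\tilde a_n\sigma_ng_ne_n$ has expected norm $o(\varepsilon_N)$; for $p=\infty$ use (10). Its law has density at most $\prod\sigma_n^{-1}$ with respect to that of $R$. Hence $R$ is negligible.

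**Comparison of covariances.** For $T\ge1$ let
$$X_T(t)=c_H^{d/2}(2\pi)^{-d\alpha}T^{dH}X(t/T).$$
Its covariance is $\prod_ik_T(s_i-t_i)$, where
$$k_T(t)=2c_H(2\pi)^{-2\alpha}T^{2H}\sum_{n\ge1}n^{-2\alpha}\cos(2\pi nt/T).$$
The classical expansion of the polylogarithm at $1$ states that
$$\sum_{n\ge1}n^{-2\alpha}\cos nx+\frac{\pi}{2c_H}|x|^{2H}$$
is analytic on $(-2\pi,2\pi)$. (See [DLMF, 25.12.12]; the case $H=\frac12$ is elementary.) Thus $k_T(t)+\frac12|t|^{2H}$ is smooth on $(-T,T)$.

Now let $T>1$, and put
$$k^0(s,t)=k_T(s-t)-k_T(s)-k_T(t)+k_T(0).$$
Then $K_H-k^0$ is smooth near $[0,1]^2$, so its restriction to $[0,1]^2$ extends to a smooth symmetric $T$-periodic kernel. The Fourier coefficients of this kernel decay rapidly. Hence, in the order of positive semidefinite kernels on $[0,1]$,
$$-k'\preceq K_H-k^0\preceq k',\qquad k'(s,t)=C\sum_{n\in\mathbb Z}\langle n\rangle^{-6\alpha}e^{2\pi in(s-t)/T}.$$
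Therefore $K_H+k'=k^0+k''$ with $0\preceq k''\preceq2k'$. All four kernels in this identity are dominated by $C(k_T+1)$.

Take the $d$-th tensor power of the identity and expand. The term $K_H^{\otimes d}$ is the covariance of $B$. The term $(k^0)^{\otimes d}$ is the covariance of $X_T$ plus a signed sum of fields obtained from $X_T$ by setting some coordinates to $0$. The covariances of these fields, and all remaining terms of the expansion, are dominated by
$$C\,k'\otimes(k_T+1)^{\otimes(d-1)},$$
up to a permutation of coordinates. This kernel is dominated by a multiple of the covariance of $R(\cdot/T)$. So on the unit cube,
$$B+R_1\overset{\rm law}=X_T+R_2\qquad\text{with }R_1,R_2\text{ negligible}.\tag{20}$$

**Conclusion.** Let $F_{X_T}$ denote the cost on the unit cube. Restriction from $[0,T]^d$ gives the first inequality below. Patching $[0,2]^d$ from $2^d$ unit cubes, with stationarity, gives the second:
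$$F_{X_T}(\varepsilon)\le F_{X_1}(T^{-dH-d/p}\varepsilon),\qquad F_{X_2}(\varepsilon)\ge2^{-d}F_{X_1}(2^{-dH}\varepsilon).$$
Combine these with (2), (5) and (20). Let $T\downarrow1$ for the upper bound, and take $T=2$ for the lower bound. We obtain $F_B(\varepsilon)\sim F_{X_1}(\varepsilon)$.

With $\kappa$ as in (1), the definitions give
$$c_H^{d/2}(2\pi)^{-d\alpha}\varepsilon_N\sim\kappa\,r_N^{-H}(\log r_N)^\nu.$$
This proves (3), and hence Theorem 1, for $(d,p)\ne(2,\infty)$. For $(d,p)=(2,\infty)$, the same argument proves the upper half of (3) with the constant (1).

## 8. The case $d=2$, $p=\infty$

Put $F=F_B$ and
$$\Lambda(\varepsilon)=\frac{\varepsilon^{1/H}F(\varepsilon)}{(\log(1/\varepsilon))^{1+1/H}}.$$
By Section 7, $\limsup_{\varepsilon\to0}\Lambda<\infty$. The known lower bound $\phi_B(\varepsilon)\ge C^{-1}\varepsilon^{-1/H}(\log(1/\varepsilon))^{1+1/H}$ [T1, BL], together with $\phi\le\psi$, gives $\liminf\Lambda>0$. It remains to prove $\limsup\Lambda\le\liminf\Lambda$.

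Fix a small $\delta>0$ and put $m=\lceil\delta^{-1/H}\rceil$. Define
$$E_if(t)=f(\lfloor m^it\rfloor/m^i),\qquad \nabla_i=E_{i+1}-E_i=E_{i+1}(I-E_i).$$
Since $B$ vanishes on the axes, we have the Smolyak-type identity
$$B=\sum_{i=0}^{k-1}\big(\nabla_i\otimes(I-E_{k-i})\big)B+\big((I-E_k)\otimes(I-E_0)\big)B+\sum_{i+i'<k}(\nabla_i\otimes\nabla_{i'})B.$$

Each of the first $k+1$ terms is the image of some $((I-E_i)\otimes(I-E_{k-i}))B$ under a contraction. By stationarity of increments and self-similarity, this field is a rescaled copy of $m^{-kH}B$ on each of $m^k$ rectangles. So each of these terms costs at most $m^kF(\delta)$ at precision $m^{-kH}\delta$.

In the last sum, at most $k$ terms have a given value of $j=k-i-i'\ge1$. Each is a step function with $m^{k-j+2}$ Gaussian values, of standard deviation at most $m^{-(k-j)H}$. A centered normal variable of standard deviation at most $\sigma$ costs at most $C+\log(\sigma/\epsilon)$ at precision $\epsilon\le\sigma$. So such a term costs at most $Cjm^{k-j+2}\log m$ at precision $m^{-kH-j}\delta$.

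Summing by (2), we get, with $C$ independent of $\delta$ and $k$,
$$F(\epsilon_k)\le(k+1)m^k\big(F(\delta)+Cm\log m\big),\qquad\epsilon_k=\frac m{m-1}(k+1)m^{-kH}\delta.$$
Consequently,
$$\limsup_{k\to\infty}\Lambda(\epsilon_k)\le\Big(\frac m{m-1}\Big)^{1/H}\frac{\delta^{1/H}(F(\delta)+Cm\log m)}{(H\log m)^{1+1/H}}=\Lambda(\delta)+o(1)\quad(\delta\to0).\tag{21}$$

We now fill the gaps between the $\epsilon_k$. Fix $\eta>0$ and a positive integer $n_0$. Given a small $\varepsilon$, take the largest $k$ with $\epsilon_k\ge n_0^H\varepsilon$, and put
$$n=\lceil(\epsilon_k/\varepsilon)^{1/H}\rceil\in[n_0,mn_0].$$
Let $B'(t_1,t_2)=B(\lfloor nt_1\rfloor/n,t_2)$. On each of $n$ strips, $B-B'$ is a rescaled copy of $n^{-H}B$, and $B'$ is a one-parameter fractional Brownian motion times a factor at most $1$. Both costs of the latter process are $O(\varepsilon^{-1/H})$ by [DS]. Hence
$$F((1+\eta)\varepsilon)\le nF(\epsilon_k)+O(\varepsilon^{-1/H}).$$
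It follows that
$$\limsup_{\varepsilon\to0}\Lambda(\varepsilon)\le(1+\eta)^{1/H}(1+1/n_0)\limsup_{k\to\infty}\Lambda(\epsilon_k).$$
Let $\eta\to0$ and $n_0\to\infty$. Then use (21), with $\delta\to0$ along a sequence realizing $\liminf\Lambda$. This shows that $\Lambda$ converges to a limit in $(0,\infty)$. So (3) holds for both costs, and Lemma 3 completes the proof of Theorem 1. ∎
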